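# Almost all twists of odd prime order have rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a global field and $\ell\ne\operatorname{char}K$ an odd prime. We prove that every abelian variety over $K$ acquires no new points in 100% of the cyclic extensions of degree $\ell$. Over function fields, with the constant field fixed, we prove that $L(E,\chi,1)\neq0$ for 100% of the characters $\chi$ of order $\ell$, for every elliptic curve $E$. Both results are unconditional and follow from a theorem on Selmer groups of arbitrary irreducible $\ell$-adic representations.

## 1. Introduction

Fix $K$ and $\ell$ as above and a primitive $\ell$-th root of unity $\zeta\in\overline{\mathbb Q}_\ell$. Order the characters $\chi:G_K\to\langle\zeta\rangle$ of order $\ell$ by the norm of the conductor. Equivalently, order the cyclic fields $K_\chi$ by discriminant. *Almost all* means natural density one.

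For an elliptic curve $E/\mathbb Q$, David, Fearnley and Kisilevsky [DFK] conjectured that $L(E,\chi,1)$ vanishes very rarely. In particular, it should be non-zero, and the rank of $E$ should not grow in $K_\chi$, for almost all $\chi$. Comeau-Lapointe, David, Lalín and Li [CDLL] studied the question over $\mathbb F_q(t)$. They showed that constant curves can have infinitely many vanishing twists, and found numerically that vanishing is rare for non-constant curves.

### Results

**Theorem 1.** *Let $A/K$ be any abelian variety. For almost all $\chi$ of order $\ell$, we have $A(K_\chi)=A(K)$, and the $\ell^\infty$-Selmer groups of $A$ over $K$ and over $K_\chi$ have the same corank.*

**Theorem 2.** *Let $K$ be a global function field. Let $V$ be a semisimple $\ell$-adic representation of $G_K$, unramified almost everywhere, and let $u_0\in\overline{\mathbb Q}_\ell^\times$. Then $L(V\otimes\chi,u)$ is non-zero at $u=u_0$ for almost all $\chi$ of order $\ell$. In particular:*

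- *for every elliptic curve $E/K$, constant or not, $L(E,\chi,s)\ne0$ at $s=1$ for almost all $\chi$;*
- *for every $s_0\in\mathbb C$, the Dirichlet $L$-function $L(\chi,s)$ is non-zero at $s_0$ for almost all $\chi$.*

**Corollary 3.** *Let $E/\mathbb Q$ have good ordinary reduction at $\ell$, with $E[\ell]$ irreducible. Suppose that the cyclotomic main conjecture holds for $(E,\ell)$ with $\mu=0$. Then $L(E,\chi,1)\neq0$ for almost all Dirichlet characters of order $\ell$.*

By Kato's divisibility [Ka, Theorem 17.4], the last hypothesis holds if the $\ell$-adic representation is surjective and the $\ell$-adic $L$-function is a unit. This covers the cubic twists of $X_0(11)$. For any non-CM curve with $L(E,1)\ne0$, it covers a set of primes $\ell$ of density one.

To state the main theorem, let $V$ be a continuous finite-dimensional representation of $G_K$ over $\mathbb Q_\ell(\zeta)$. Assume it is unramified outside a finite non-empty set $S$ containing the archimedean and $\ell$-adic places. Put
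$$V'=V^*(1),\qquad V_\chi=V\otimes\chi,\qquad V'_\chi=V'\otimes\chi^{-1}.$$
For $v\in S$, choose any subspace $\mathcal L_v\subset H^1(G_v,V_\chi)$ depending only on $\chi|_{G_v}$. Let $\operatorname{Sel}(V_\chi)$ consist of the classes that are unramified outside $S$ and lie in $\mathcal L_v$ for $v\in S$. Define $\operatorname{Sel}(V'_\chi)$ using the annihilators $\mathcal L_v^\perp$.

**Main Theorem.** *If $V$ is irreducible, then for almost all $\chi$ at least one of $\operatorname{Sel}(V_\chi)$ and $\operatorname{Sel}(V'_\chi)$ is zero.*

There is no hypothesis on the residual representation or on self-duality. We do not obtain a rate of convergence, nor the finiteness of vanishing twists predicted in [DFK] for $\ell\ge7$.

### Previous results

- Mazur and Rubin [MR] proved that $A(K_\chi)=A(K)$ for infinitely many $\chi$, for suitable simple $A$ and a positive density of $\ell$.
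- Under various hypotheses on $E/\mathbb Q$, Fearnley–Kisilevsky–Kuwata [FKK] and Kriz–Nordentoft [KN] obtained non-vanishing twists, the latter $\gg X/(\log X)^{1-\alpha}$ of them up to conductor $X$. See also [FN].
- For elliptic curves with large mod $\ell$ image, Park [Pa] studied the first Selmer layer over $\mathbb F_q(t)$, and Keliher–Park [KP] did so over number fields under ERH. The lower density for rank stability in [KP] is $\prod_{k\ge0}(1+\ell^{-k})^{-1}<1/2$.
- Over number fields, Smith [S1, S2] bounded the exponential moments of $\operatorname{rank}A(K_\chi)$. His distribution theorem [S2, Theorem 2.14] needs several residual hypotheses. For odd $\ell$ it excludes self-dual modules, and hence $E[\ell^\infty]\otimes\mathbb Z_\ell[\zeta]$.
- For Dirichlet $L$-functions over $\mathbb F_q(t)$, David–Florea–Lalín [DFL] proved a positive proportion of central non-vanishing for characters of fixed order. Koymans–Pagano–Shusterman [KPS] proved density one for imaginary *quadratic* characters when $q\equiv1\pmod 8$.

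To my knowledge, the density-one statements above are new already for elliptic curves and $\ell=3$.

### Method

We follow Smith's strategy. Grids of twists, closure on boxes, and symbols governing Cassels–Tate pairings come from [S1, S2]. Repeated Cauchy–Schwarz and a descending chain argument are used in [KPS], which credits the former to Koymans and Smith. The moment estimate in §6 is in the tradition of Heath-Brown and Fouvry–Klüners.

Three further ingredients remove the hypotheses.

1. We view a Selmer class as an affine action in which inertia groups are rotations, and work in the lattice spanned by their centres.
2. We lift cocycles to a free group, where they exist for every twist.
3. We express the variation of the Cassels–Tate pairing as a matrix entry of a Heisenberg representation. Since $\ell$ is odd, this entry oscillates at every second level, even for a class paired with its own conjugate.

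## 2. Notation

Put $O=\mathbb Z_\ell[\zeta]$ and $\lambda=\zeta-1$. For an $O$-module $T$, write $T_n=T/\lambda^nT$ and $\bar T=T_1$. Fix a generator of $\mathbb Z_\ell(1)$, and let $\kappa$ be the cyclotomic character. Write $N^\vee=\operatorname{Hom}(N,\mathbb F_\ell(1))$ and $e(t)=\exp(2\pi it/\ell)$.

A cochain on $G_v$ is *unramified* if it is inflated from $G_v/I_v$. Unramified 2-cocycles have invariant zero. We use the standard duality theorems of [NSW, Chapters VII–VIII].

Enlarging $S$, with unramified conditions at the new places, does not change the Selmer groups. We may therefore assume that the $S$-class group is trivial, and that an $S$-unit which is an $\ell$-th power at every $v\in S$ is an $\ell$-th power.

Let $\mathcal P$ be the set of primes $P\notin S$ with $NP\equiv1\pmod\ell$. By class field theory, each $P\in\mathcal P$ has a character $\chi_P$ of order $\ell$ that is ramified at $P$ and unramified outside $S\cup\{P\}$. Every $\chi$ is then uniquely of the form
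$$\chi=\chi_S\prod_{P\mid\mathfrak a}\chi_P^{e_P},\qquad e_P\in\mathbb F_\ell^\times,$$
where $\chi_S$ is unramified outside $S$ and $\mathfrak a$ is a squarefree product of primes of $\mathcal P$. The conductor has norm $\asymp N\mathfrak a$.

Choose a Frobenius element $\sigma_P\in G_P$, and $\tau_P\in I_P$ with $\chi_P(\tau_P)=\zeta$. There is $t_P\in\mathbb F_\ell^\times$ such that
$$\operatorname{inv}_P(\theta\cup\phi)=t_P\,\phi(\sigma_P)\big(\theta(\tau_P)\big)\tag{2.1}$$
whenever $N$ is an unramified $\mathbb F_\ell[G_P]$-module, $\theta\in Z^1(G_P,N)$, and $\phi\in Z^1(G_P,N^\vee)$ is unramified.

Since $V$ and $V'$ are irreducible, they have finitely many stable lattices $T$ up to scaling. Fix a finite Galois extension $L/K$, unramified outside $S$ and containing $\mu_\ell$, with two properties: $G_L$ acts trivially on every $\bar T$, and every $\bar T$-valued cocycle unramified outside $S$ vanishes on $G_L$.

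For finite $\Sigma$ with $S\subset\Sigma\subset S\cup\mathcal P$, let $G(\Sigma)$ be the Galois group over $K$ of the maximal pro-$\ell$ extension of $L$ unramified outside $\Sigma$. Fix finitely many $g_i\in G_K$ that generate $G(S)$ topologically.

Then the $g_i$ and the $\tau_P$, for $P\in\Sigma\setminus S$, generate $G(\Sigma)$. Indeed, the subgroup they generate surjects onto $G(S)$. Its intersection with the image of $G_L$ therefore has a $\operatorname{Gal}(L/K)$-stable image in the Frattini quotient of that pro-$\ell$ group. This image contains all inertia outside $S$, so it is everything.

The *type* of $P\in\mathcal P$ consists of $\sigma_P|_L$, $t_P$, the values $\chi_P(g_i)$, and the restrictions $\chi_P|_{G_v}$ for $v\in S$. There are finitely many types.

## 3. Grids

Let $X\to\infty$, put $\Lambda=\log\log X$, and fix a sufficiently small $\eta>0$. A quantity is *negligible* if it is $O(\exp(-(\log X)^c))$ for some $c>0$. This property survives multiplication by $\exp(O(\Lambda^3))$. The constants in expressions $O(\eta\Lambda)$ do not depend on $\eta$.

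We use two classical estimates.

**(A)** Let $F/K$ be separable of bounded degree, and let $\phi$ be a ramified complex character of $G_F$ of order $\ell$. Let $D\ge3$ bound the norm of its conductor and the discriminant of $F$ (for function fields, $q^{\operatorname{genus}F}$). If
$$(\log X)^{\eta/2}\log D\le\log y\le2\log X,$$
then $y^{-1}\sum_{N\mathfrak q\le y}\phi(\mathfrak q)$ is negligible, where the sum is over primes of $F$.

For number fields this follows from [IK, Theorems 5.13 and 5.35]. There is no exceptional zero because $\phi$ is not real. For function fields it follows from Weil's theorem.

**(B)** We have $M(X):=\sum_{N\mathfrak a\le X}(\ell-1)^{\omega(\mathfrak a)}\asymp X(\log X)^{k-1}$, where $k=(\ell-1)/[K(\mu_\ell):K]\ge1$. For bounded $h\ge0$ on $\mathcal P$, extended multiplicatively,
$$\sum_{N\mathfrak a\le X}(\ell-1)^{\omega(\mathfrak a)}h(\mathfrak a)\ll M(X)\exp\Big((\ell-1)\sum_{P\in\mathcal P,\ NP\le X}\frac{h(P)-1}{NP}\Big).$$
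See [Wr] and [HT, Theorem 01]. The proof of the latter uses only Chebyshev's bound and works over any global field.

By (B), we may order characters by $N\mathfrak a$ when proving that a set has density zero.

Cut $(1,\infty)$ into intervals $(\varrho^m,\varrho^{m+1}]$, where $\varrho=1+1/\Lambda$. If $NP$ lies in the interval with upper endpoint $y$, put $u(P)=\log\log y/\Lambda$. Call $P$ *small* if $u(P)\le\eta$, and *large* otherwise.

A *cell* is the set of large primes of one type in one interval. It is *thin* if it has fewer than $y/(\log X)^3$ elements. In each interval, choose a largest cell among those consisting of primes that split completely in $L$, and call it *popular*.

A *grid* is obtained by fixing $\chi_S$, the small prime factors of $\mathfrak a$, the cells of the large factors (in distinct intervals), and all exponents. It is a product $\Omega=\prod_{j=1}^r\Omega_j$, where $\Omega_j$ is a singleton for small $j$. Write $u_j$ for the value of $u$ on $\Omega_j$.

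The *blocks* $B_1,B_2,B_3$ consist of the indices of popular cells with $u_j$ in $[0.2,0.3]$, $[0.5,0.6]$ and $[0.8,0.9]$ respectively. For constants $C_0,\delta_0>0$, call a grid *good* if:

- $r\le C_0\Lambda$ and no cell is thin;
- at most $C_0\eta\Lambda$ indices are small, and at most $C_0\eta\Lambda$ have $u_j$ in any given interval of length $2\eta$;
- each block has at least $\delta_0\Lambda$ elements.

We consider only grids containing a character with $N\mathfrak a\le X$.

**Lemma 3.1.** *For suitable $C_0,\delta_0$ independent of $\eta$, the good grids contain almost all characters with $N\mathfrak a\le X$. They are disjoint and have total size $O(M(X))$.*

*Proof.* Apply (B) with $h=2$ or $h=1/2$ on the relevant sets of primes and $h=1$ elsewhere. This gives the bounds on the numbers of indices, since the primes eligible for each block have $\sum1/NP\gg\Lambda$.

The proportion of characters with $\mathfrak d\mid\mathfrak a$ is $\ll(\ell-1)^{\omega(\mathfrak d)}/N\mathfrak d$. Hence a proportion $O(\Lambda/(\log X)^2)$ involve a thin cell, and a proportion $O(\Lambda/(\log X)^\eta)$ have two large factors in one interval. Finally, $N\mathfrak a$ varies on a good grid by a factor at most $\varrho^r=O(1)$. ∎

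**Lemma 3.2.** *Almost all $\chi$ have the following property. Let $\phi$ be a character of $G_L$ of order $\ell$, unramified outside $S$ and the small factors of $\mathfrak a$, and ramified above one of those factors. Then $\phi$ is non-trivial at some prime above a large factor of $\mathfrak a$.*

*Proof.* Fix the small part $\mathfrak m$ of $\mathfrak a$. We may assume $\omega(\mathfrak m)\le C_0\eta\Lambda$. Then $\log N\mathfrak m\ll\Lambda(\log X)^\eta$, and there are $\exp(O(\eta\Lambda))$ possible $\phi$.

For each $\phi$, consider the completely split primes $P$ with $0.5\le u(P)\le0.9$ above which $\phi$ is somewhere non-trivial. By (A) and partial summation, they have $\sum1/NP\gg\Lambda$. By (B), the number of characters with small part $\mathfrak m$ that avoid these primes is
$$\ll M(X)e^{-c\Lambda}(\ell-1)^{\omega(\mathfrak m)}/N\mathfrak m,$$
with $c>0$ independent of $\eta$. Summing over $\phi$ and $\mathfrak m$ costs a factor $\exp(O(\eta\Lambda))$. ∎

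From now on fix a good grid $\Omega$, with the uniform probability measure. All estimates are uniform in $\Omega$. Replacing $\chi_P$ and $\tau_P$ by powers, we may write its characters as $\chi_x=\chi_S\prod_j\chi_{x_j}$ for $x\in\Omega$. The following are independent of $x$: the values $\chi_x(g_i)$, the restrictions $\chi_x|_{G_v}$ for $v\in S$, and
$$\sigma_j:=\sigma_{x_j}|_L,\qquad t_j:=t_{x_j}.$$

Put $\Sigma=S\cup\bigcup_j\Omega_j$ and $G=G(\Sigma)$. Let $\mathfrak F\to G$ be the surjection from the free profinite group on the symbols $g_i$ and $\tau_P$, for $P\in\Sigma\setminus S$. Fix lifts of the $\sigma_P$ to $\mathfrak F$. A function on $\mathfrak F$ is *genuine* if it factors through $G$.

## 4. A bilinear estimate

Let $\Sigma_0\subset\Sigma$ consist of $S$ and boundedly many further primes. Let $N$ be an $\mathbb F_\ell[G]$-module of bounded order, unramified outside $\Sigma_0$. For $P\in\Sigma\setminus\Sigma_0$ and $m\in N$, let $\theta_{P,m}\in Z^1(\mathfrak F,N)$ take the value $m$ at $\tau_P$ and $0$ at the other generators. We use the same notation for $N^\vee$.

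**Lemma 4.1.** *One can colour $\Sigma\setminus\Sigma_0$ with $O(1)$ colours so that the following holds, where $\sim$ means "has the same colour as".*

*(a) If $P\sim P'$, then $t_P=t_{P'}$, and $\sigma_P$ and $\sigma_{P'}$ act identically on $N$. For $m\in N^{\sigma_P}$, the cocycle $\theta=\theta_{P,m}-\theta_{P',m}$ is genuine and vanishes on $G_v$ for $v\in\Sigma_0$. The same holds for $N^\vee$.*

*(b) Suppose also that $Q\sim Q'$ lie outside $\{P,P'\}$. Let $w\in(N^\vee)^{\sigma_Q}$ and $\phi=\theta_{Q,w}-\theta_{Q',w}$. Then*
$$t_Q\,w\big(\theta(\sigma_Q)-\theta(\sigma_{Q'})\big)=t_P\,\big(\phi(\sigma_P)-\phi(\sigma_{P'})\big)(m).$$

*Proof.* First colour $P$ by $t_P$, the action of $\sigma_P$, and the values at $\sigma_P$ of the boundedly many genuine $N^\vee$-valued cocycles unramified outside $\Sigma_0$. Fix a prime $P_0$ of each colour.

Let $P\ne P_0$ have the colour of $P_0$, and let $m\in N^{\sigma_P}$. By (2.1) and Poitou–Tate duality, there is a genuine cocycle $\Theta_{P,m}$, unramified outside $\Sigma_0\cup\{P,P_0\}$, with values $m$ at $\tau_P$ and $-m$ at $\tau_{P_0}$. Put $\Theta_{P_0,m}=0$.

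Refine the colouring by recording $\Theta_{P,m}(g_i)$ and $\Theta_{P,m}|_{G_v}$ for all $m$, $i$ and $v\in\Sigma_0$. If now $P\sim P'$, then $\Theta_{P,m}-\Theta_{P',m}$ agrees with $\theta$ on every generator, so the two are equal. Repeating the construction for $N^\vee$ proves (a).

Part (b) is the reciprocity law $\sum_v\operatorname{inv}_v(\theta\cup\phi)=0$, evaluated by (2.1). ∎

**Lemma 4.2.** *Let $a,b$ be large indices with $|u_a-u_b|\ge\eta$, and suppose $u(P)<\min(u_a,u_b)$ for $P\in\Sigma_0\setminus S$. Let $m\in N$ and $w\in N^\vee$ satisfy $w(gm)\ne0$ for some $g\in G$. Let $|\alpha|,|\beta|\le1$, with $\alpha$ supported on primes $P$ with $\sigma_Pm=m$, and $\beta$ on primes $Q$ with $\sigma_Qw=w$. Then*
$$\mathbb E_{P\in\Omega_a,\,Q\in\Omega_b}\ \alpha(P)\beta(Q)\,e\big(w(\theta_{P,m}(\sigma_Q))\big)$$
*is negligible.*

*Proof.* We may restrict $P$ and $Q$ to one colour each. By Lemma 4.1(b), the phase then equals $(t_a/t_b)\,\theta_{Q,w}(\sigma_P)(m)$ up to functions of one variable. By symmetry we may therefore assume $u_b>u_a$. After changing $\beta$, we may replace $\theta_{P,m}$ by the genuine cocycle $\theta_P=\theta_{P,m}-\theta_{P_0,m}$, for a fixed $P_0\in\Omega_a$ of the same colour.

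Let $G_F$ be the stabiliser of $w$ in $G_{K(\mu_\ell)}$. Then $\phi_P=e(w\circ\theta_P)$ is a character of $G_F$. For $P\neq P'$ the character $\phi_P\overline{\phi_{P'}}$ is ramified, since its value at $g\tau_Pg^{-1}$ is $e(w(gm))$. Each $\sigma_Q$ is a Frobenius element for a prime of $F$ of norm $NQ$.

Apply Cauchy–Schwarz and extend the outer sum by positivity. The square of the absolute value of our average is at most
$$\frac1{|\Omega_b||\Omega_a|^2}\sum_{P,P'}\Big|\sum_{\mathfrak q}\phi_P\overline{\phi_{P'}}(\mathfrak q)\Big|,$$
where $\mathfrak q$ runs over all primes of $F$ with norm in the interval of $\Omega_b$. For $P\ne P'$, estimate (A) applies with $\log D\ll(\log X)^{u_a}$. Since the cells are not thin, these terms and the diagonal terms contribute negligibly. ∎

## 5. Cocycles on the free group

Fix stable lattices $T\subset V$ and $T'\subset V'$. Rescale the pairing so that $\langle T',T\rangle=O(1)$, the Tate twist of $O$. The pairing need not be perfect.

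For $x\in\Omega$ and $n\ge3$, let $Z_n(x)$ be the group of cocycles $c:G\to T_n\otimes\chi_x$ such that:

- $c(\tau_P)=0$ if $P\in\Sigma\setminus S$ is not a coordinate of $x$;
- $c(\tau_{x_j})=(1-\zeta)p_j$ for some $p_j\in T_{n-1}$;
- for $v\in S$, the restriction $c|_{G_v}$ lifts to a $T$-valued cocycle with class in $\mathcal L_v$.

We call the $p_j$ the *centres* of $c$. Under the affine action $g*p=\chi_x(g)gp+c(g)$, the element $\tau_{x_j}$ is a rotation about $p_j$. We have
$$c(g)\equiv p_j-\chi_x(g)gp_j\pmod{\lambda^{n-1}}\qquad(g\in G_{x_j}).\tag{5.1}$$
Indeed, after subtracting a coboundary, $c$ vanishes on inertia. Then $\zeta c(g)=c(\tau_{x_j}g)=c(g)$.

Define $Z'_n(x)$ and $p'_j$ in the same way from $T'$, $\chi_x^{-1}$, $\zeta^{-1}$ and $\mathcal L_v^\perp$.

The *parameter* of $c$ is $\xi=\big((c(g_i))_i,(c|_{G_v})_{v\in S},(p_j)_j\big)$. Through its parameters, $Z_n(x)$ is a subgroup of a group $\Xi_n$ that is independent of $x$ and has order $\exp(O_n(\Lambda))$. Likewise $Z'_n(x)\subset\Xi'_n$.

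Now take arbitrary parameters $\xi,\xi'$. Lift the entries $c(g_i),p_j,c'(g_i),p'_j$ to $T$ and $T'$, lifting $0$ to $0$. For every $x$, the prescribed values on generators define cocycles
$$c_x:\mathfrak F\to T\otimes\chi_x,\qquad c'_x:\mathfrak F\to T'\otimes\chi_x^{-1}.$$
We also allow a coordinate $j$ of $x$ to be omitted. This means that $\chi_x,c_x,c'_x$ are trivial on $\tau_P$ for all $P\in\Omega_j$, and unchanged on the other generators.

There is a unique cochain $H_x$ on $\mathfrak F$ that vanishes on the generators and satisfies $dH_x=c'_x\cup c_x$. Equivalently,
$$\rho_x(g)=\begin{pmatrix}\kappa(g)&\langle c'_x(g),\chi_x(g)g\,\cdot\,\rangle&-H_x(g)\\0&\chi_x(g)g&c_x(g)\\0&0&1\end{pmatrix}$$
is a representation of $\mathfrak F$. The matrices $\rho_x(g_i)$ do not depend on $x$. Moreover
$$\rho_x(\tau_{x_j})=1+\lambda m_j,\qquad m_j=\begin{pmatrix}0&p'_j&0\\0&1&-p_j\\0&0&0\end{pmatrix},\tag{5.2}$$
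and $\rho_x(\tau_P)=1$ for all other $P$.

A *$J$-box* is a set $\prod_{j\in J}\{x_j^0,x_j^1\}$, with the other coordinates fixed or omitted. It is *degenerate* if $x_j^0=x_j^1$ for some $j$.

On a non-degenerate box, let $\mathcal A$ be the $O$-algebra of functions generated by $z_j=\lambda\cdot1[x_j=x_j^1]$. It has basis $z_U=\prod_{j\in U}z_j$ for $U\subset J$, and
$$\bar{\mathcal A}=\mathcal A/\lambda\mathcal A=\mathbb F_\ell[z_j:j\in J]/(z_j^2).$$
Let $\operatorname{top}$ denote the coefficient of $z_J$. Let $\Delta_J$ be the alternating sum over the vertices, with sign $+$ at $x^1$. Then $\Delta_Jf=\lambda^{|J|}\operatorname{top}f$ for $f\in\mathcal A$. Applying this formula to faces gives
$$f\in\mathcal A,\quad f\equiv0\bmod\lambda^{|J|+1}\text{ at every vertex}\quad\Longrightarrow\quad f\in\lambda\mathcal A.\tag{5.3}$$

For fixed $g$, the functions $\rho_x(g)$ and $c'_x(g)$ of $x$ have entries in $\mathcal A$, because this holds for the generators. Their reductions modulo $\lambda\mathcal A$ do not change if coordinates outside $J$ are altered or omitted. Write $C$ and $C'$ for the reductions of $c_x$ and $c'_x$.

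**Lemma 5.1.** *(a) If $|J|=n$ and $\xi\in Z_n(x)$ at all vertices but one, then this also holds at the last vertex.*

*(b) If $|J|<n$ and $\xi\in Z_n(x)$ at all vertices, then $C$ is genuine.*

*The same statements hold for $\xi'$ and $C'$.*

*Proof.* We have $\xi\in Z_n(x)$ exactly when $c_x\bmod\lambda^n$ vanishes on $\ker(\mathfrak F\to G)$ and has the prescribed values above $G_v$ for $v\in S$. So (a) follows from $\Delta_Jc_x\equiv0\pmod{\lambda^n}$, and (b) from (5.3). ∎

## 6. The first layer

Let $W(x)$ be the group of cocycles $G\to T_2\otimes\chi_x$ that are unramified outside $S\cup\{x_j\}$ and are coboundaries on every $G_{x_j}$. Let $W_n(x)$ be the image of $Z_n(x)$ modulo $\lambda^2$. By (5.1),
$$W(x)\supset W_3(x)\supset W_4(x)\supset\cdots.$$
Define $W'(x)$ and $W'_n(x)$ similarly.

An element $c\in W(x)$ has centres $p_j\in\bar T$. Its affine action on $\bar T$ is unramified outside $S$. This action therefore factors through $\operatorname{Gal}(L/K)$ and is determined by the $c(g_i)$.

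We say that a set of centres *spans* if their orbits affinely span $\bar T$. We call $c$ *full* if $j\mapsto p_j$ maps each of $B_1,B_2,B_3$ onto $\bar T$.

**Proposition 6.1.** *(a) The expected number of non-full $c\in W(x)$ whose large centres span is $o(1)$.*

*(b) The expected number of full $c\in W(x)$ is bounded.*

*The same statements hold for $W'(x)$.*

*Proof.* Fix the values $c(g_i)$, for which there are boundedly many choices, and then fix the centres. Since $\sigma_j*p_j=p_j$, there are at most $h_j=|\bar T^{\sigma_j}|$ choices for $p_j$. Lift these data to $T$ and form the affine action of $\mathfrak F$ given by $c_x$.

If the data come from an element of $W(x)$, then for each $j$
$$F_j(x):=\lambda^{-1}(\sigma_{x_j}*p_j-p_j)\in U_j:=\bar T/(\sigma_j-1)\bar T$$
vanishes. Note that $|U_j|=h_j$.

Let $N$ be the module of affine maps $Y:\bar T\to\bar T$, with $(gY)(p)=gY(g^{-1}*p)$. In this proof, $m_i\in N$ denotes the map $p\mapsto p-p_i$. It is fixed by $\sigma_i$. On the lower right $2\times2$ block we have
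$$\rho_x\equiv\Big(1+\lambda\sum_i\theta_{x_i,m_i}\Big)\rho_\varnothing\pmod{\lambda^2},$$
since both sides are homomorphisms and agree on generators. Hence
$$F_j(x)=(\text{a function of }x_j)+\sum_{i\ne j}\theta_{x_i,m_i}(\sigma_{x_j})(p_j).\tag{6.1}$$

A functional $w_j$ on $U_j$ defines a $\sigma_j$-invariant element $\hat w_j\in N^\vee$ by $\hat w_j(Y)=w_j(Y(p_j))$. It satisfies
$$\hat w_j(gm_i)=w_j(p_j-g*p_i).$$

Given a set $R$ of large indices, call a large index $b\notin R$ *tested* if the centres $p_a$ with $a\in R$ and $|u_a-u_b|\ge\eta$ span. Let $D$ be the set of tested indices, and let $D_0$ be any set of small indices. We claim that
$$\Pr(F_j=0\text{ on }D\cup D_0)=\Pr(F_j=0\text{ on }D_0)\prod_{j\in D}h_j^{-1}+\text{negligible}.\tag{6.2}$$

To see this, expand the indicator in characters $e(\sum w_jF_j)$. If $w_b\ne0$ for some $b\in D$, there are $a\in R$ and $g$ with $|u_a-u_b|\ge\eta$ and $\hat w_b(gm_a)\neq0$. Fix all coordinates except $x_a$ and $x_b$. Since $F_a$ does not occur, the only term involving both variables is $\hat w_b(\theta_{x_a,m_a}(\sigma_{x_b}))$. Lemma 4.2, with $\Sigma_0=S$, now gives (6.2).

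(a) Choose a spanning set $R$ of large indices with $|R|\le\dim\bar T+1$. All but $O(\eta\Lambda)$ indices are tested. By (6.2), the data occur with probability at most $e^{O(\eta\Lambda)}\prod_jh_j^{-1}$.

On the blocks we have $\sigma_j=1$. The number of non-full choices of centres is therefore
$$\ll(1-1/|\bar T|)^{\delta_0\Lambda}\prod_jh_j.$$
This proves (a) for $\eta$ small enough.

(b) Choose $R_1\subset B_1$ and $R_3\subset B_3$ on each of which $j\mapsto p_j$ is a bijection onto $\bar T$. Put $R=R_1\cup R_3$. Every large index outside $R$ is tested.

Colour the primes by Lemma 4.1. Choose one representative of each colour among the small indices, and write $j^*$ for the representative of the colour of $j$. Let $D_0$ consist of the remaining small indices, and put $U=\bigoplus_{j\in D_0}U_j$. Only boundedly many indices lie outside $D\cup D_0$. By (6.2), it suffices to prove
$$\Pr(F_j=0\text{ on }D_0)\ll1/|U|.\tag{6.3}$$

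Fix the coordinates outside $R_3$. By (6.1), the vector $(F_j)_{j\in D_0}$ is a constant plus $\sum_{a\in R_3}f_a(x_a)$, where
$$f_a(P)=\big(\theta_{P,m_a}(\sigma_{x_j})(p_j)\big)_{j\in D_0}.$$
Define a homomorphism $\phi_a:G_L\to U$ by requiring, for every functional $w=(w_j)$ on $U$, that
$$w(\phi_a(g))=\sum_{j\in D_0}\frac{t_a}{t_j}\big(\theta_{x_j,\hat w_j}-\theta_{x_{j^*},\hat w_j}\big)(g)(m_a).$$
Split $\Omega_a$ into boundedly many classes, according to colour and the values $\theta_{P,m_a}(\sigma_{x_{j^*}})$. By Lemma 4.1(b), $f_a(P)-\phi_a(\sigma_P)$ is constant on each class.

We have $\phi_a(\tau_{x_j})=(t_a/t_j)(p_j-p_a)\in U_j$. Since $p_a$ runs over $\bar T$, the images $U^a$ of the maps $\phi_a$ together span $U$.

If $w\circ\phi_a\ne0$, then $(g\hat w_j)(m_a)\ne0$ for some $g$ and $j$, because the cocycles above take values in the span of the $g\hat w_j$. So $w\circ\phi_a$ is ramified above $x_j$. By (A), $\phi_a$ is therefore equidistributed in $U^a$, with negligible error, on the primes of $L$ in the interval of $\Omega_a$.

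Since $\Omega_a$ is popular and not thin, there are $\ll|\Omega_a|$ such primes. Thus the law of $f_a(x_a)$ is dominated by a sum of boundedly many uniform measures on cosets of $U^a$. The variables $x_a$ are independent, so (6.3) follows. ∎

## 7. The Cassels–Tate pairing on a box

Fix $n\ge3$, an index $b$, and parameters $\xi,\xi'$ with $p_b=0$ and $p'_b=0$.

Let $\Gamma$ be a 3-cocycle of $G_{K,\Sigma}$ with values in $O_{n+1}(1)$. Suppose we are given local cochains $\gamma_v$ with $d\gamma_v=\Gamma|_{G_v}$ for $v\in\Sigma$. Since $\ell$ is odd, $\operatorname{cd}_\ell G_{K,\Sigma}\le2$, so $\Gamma=d\omega$ for some $\omega$. Put
$$\int(\Gamma,\gamma)=\sum_{v\in\Sigma}\operatorname{inv}_v(\gamma_v-\omega)\in O_{n+1}.$$
This is independent of $\omega$ by reciprocity, and it is additive.

Suppose $\xi\in Z_n(x)$ and $\xi'\in Z'_n(x)$, with cocycles $c$ and $c'$. Choose a cochain $\tilde c:G\to T_{n+1}$ lifting $c$. Choose local cocycles $k_v$ with values in $T_{n+1}\otimes\chi_x$ as follows.

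- For $v\in S$, reduce a $T$-valued lift of $c|_{G_v}$ with class in $\mathcal L_v$, chosen independently of $x$.
- For $v=x_j$, put $k_v(g)=p_j-\chi_x(g)gp_j$.
- Otherwise, take an unramified lift of $c|_{G_v}$.

The cochain $\epsilon_v=\tilde c|_{G_v}-k_v$ is divisible by $\lambda^{n-1}$ if $v$ is a coordinate of $x$, and by $\lambda^n$ otherwise. Define
$$\Phi(x)=\int\big(c'\cup d\tilde c,\ (-c'\cup\epsilon_v)_v\big).$$
This is Tate's formula for a Cassels–Tate pairing. It involves $c'$ only modulo $\lambda^2$.

**Lemma 7.1.** *If $c'\bmod\lambda^2$ lies in $W'_{n+1}(x)$, then $\Phi(x)=0$.*

*Proof.* Replace $c'$ by some $c''\in Z'_{n+1}(x)$ congruent to it modulo $\lambda^2$, and take $\omega=-c''\cup\tilde c$. The local terms become $\operatorname{inv}_v(c''\cup k_v)$. They vanish on $S$ by orthogonality, at $x_j$ because $k_v$ is a coboundary, and elsewhere because both factors are unramified. ∎

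Let $x\setminus b$ denote $x$ with its $b$-th coordinate omitted. Define, for all $x\in\Omega$,
$$\Psi(x)=H_{x\setminus b}(\sigma_{x_b}).$$

**Proposition 7.2.** *Consider a $J$-box with $|J|=n$ and $b\in J$, such that $\xi\in Z_n(x)$ and $\xi'\in Z'_n(x)$ at every vertex. Write $Q=x_b^0$ and $Q'=x_b^1$. Assume that:*

1. *$\nu=\chi_{Q'}/\chi_Q$ is trivial on $G_P$ for every prime $P\ne Q,Q'$ occurring in a vertex;*
2. *every cocycle $\mathfrak F\to\mathbb F_\ell(1)$ vanishing on all the $\tau_P$ takes equal values at $\sigma_Q$ and $\sigma_{Q'}$.*

*Then $\Delta_J\Phi=-t_b\lambda\,\Delta_J\Psi$ in $O_{n+1}$.*

*Proof.* Both sides vanish on degenerate boxes, so assume the box is non-degenerate. Note that $\nu$ is also trivial on $G_v$ for $v\in S$.

*Step 1: one edge.* Take an edge in direction $b$, and use subscripts $0$ and $1$ for its ends. The cochain $\delta=\tilde c_1-\tilde c_0$ is divisible by $\lambda$, and $c'_0\equiv c'_1\pmod\lambda$. We have
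$$(d_1\tilde c_1-d_0\tilde c_0)(h,k)=d_0\delta(h,k)+(\nu(h)-1)\chi_0(h)h\,c_1(k).$$
Also $c'_0\cup d_0\delta=-d(c'_0\cup\delta)$. Hence $\Phi_1-\Phi_0=\int(\Gamma,\gamma)$, where
$$\Gamma(g,h,k)=(\nu(h)-1)\langle c'_0(g),\chi_0(gh)gh\,c_1(k)\rangle,$$
$$\gamma_v=-c'_1\cup\epsilon_{1,v}+c'_0\cup\epsilon_{0,v}+c'_0\cup\delta.$$

We claim that $\gamma_v$ is zero for $v\in S$ and unramified for all other $v$. There are three cases.

- Suppose $v\in S$, or $v$ is a common coordinate of the two ends. Then $k_{0,v}=k_{1,v}$. Also $c'_0\equiv c'_1\pmod{\lambda^2}$ on $G_v$, by the definition of parameters or by (5.1). So $\gamma_v=0$.
- Suppose $v\notin S$ is a coordinate of neither end. Both $\epsilon$'s are divisible by $\lambda^n$. So $\gamma_v=c'_0\cup(k_{1,v}-k_{0,v})$, which is unramified.
- Suppose $v\in\{Q,Q'\}$. By (5.1), the dual cocycle of the end containing $v$ is divisible by $\lambda^{n-1}$ on $G_v$. The other is then divisible by $\lambda$. So the first two terms of $\gamma_v$ vanish, and $\gamma_v=c'_0\cup(c_1-c_0)$. The functions $c'_0,c_0,c_1$ are unramified at $v$ because $p_b$ and $p'_b$ are zero. The factor $\chi_0$ in the cup product is unramified at $Q'$. At $Q$ it can be dropped, since $\gamma_Q$ is divisible by $\lambda^n$.

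*Step 2: summing over edges.* Put $J'=J\setminus\{b\}$, and write $\nu\equiv1+\lambda\psi\pmod{\lambda^2}$. Let $C,C'$ be the genuine cocycles given by Lemma 5.1(b) on the $J'$-box. They are the same on the two faces $x_b=Q$ and $x_b=Q'$. Then
$$\Delta_{J'}\Gamma=\lambda^n\operatorname{top}(C'\cup\psi\cup C).$$

At each vertex, $c'\cup c$ has all local invariants zero in $O_n$. At the coordinates of the vertex this follows from (5.1), since $2n-2\ge n$. At the other places it follows as in Lemma 7.1. Applying $\Delta_{J'}$ shows that $\operatorname{top}(C'\cup C)$ is everywhere locally trivial. By the Brauer–Hasse–Noether theorem, it equals $dH$ for a cochain $H:G_K\to\mathbb F_\ell(1)$.

The $S$-class group is trivial. After adding a Kummer cocycle, we may therefore assume that $H$ vanishes on inertia outside $\Sigma$ and that $H(\tau_P)=0$ for $P\in\Sigma\setminus S$. Then $H$ factors through $G$, by the maximality in the definition of $G$.

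The pointwise product $\psi C'$ satisfies $d(\psi C')=-\psi\cup C'-C'\cup\psi$. Therefore
$$\omega=\psi\cup H-\operatorname{top}\big((\psi C')\cup C\big)$$
satisfies $d\omega=\operatorname{top}(C'\cup\psi\cup C)$, and
$$\Delta_J\Phi=\sum_v\operatorname{inv}_v(\Delta_{J'}\gamma_v-\lambda^n\omega).$$

On $S$ and at the primes in hypothesis 1, $\psi$ vanishes, and so does $\omega$. At the other places different from $Q$ and $Q'$, $\omega$ is unramified. By Step 1, none of these places contributes.

On $G_Q$ and $G_{Q'}$, both $C$ and $C'$ are multiples of $z_{J'}$, by (5.1). Their products vanish there. So $\omega=\psi\cup H$ on these groups, and $H$ restricts to an unramified homomorphism. Since $\psi(\tau_{Q'})=1$ and $\psi(\tau_Q)=-1$, formula (2.1) gives
$$\Delta_J\Phi=-t_b\lambda^n\big(H(\sigma_{Q'})-H(\sigma_Q)\big).$$

Finally, $H$ and $\operatorname{top}H_{x\setminus b}\bmod\lambda$ have the same coboundary on $\mathfrak F$, and both vanish on all the $\tau_P$. By hypothesis 2, we may replace the first by the second in the last formula. ∎

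## 8. Equidistribution

Call $(\xi,\xi')\in\Xi_n\times\Xi'_n$ *admissible* if there are $b\in B_3$, $a\in B_2$, a set $I\subset B_1$ with $|I|=n-2$, and $(o,o')\in\bar T\times\bar T'$ such that:

- $p_b=0$ and $p'_b=0$;
- $(p_i,p'_i)\equiv(o,o')\pmod\lambda$ for all $i\in I$;
- in $\mathbb F_\ell$ we have
$$\langle o',p_a-o\rangle+(-1)^n\langle p'_a-o',o\rangle\ne0.\tag{8.1}$$

Fix an additive character $\mathbf e$ of $O_{n+1}$ with $\mathbf e(\lambda^nt)=e(t)$, and lift $t_b$ to an integer.

**Proposition 8.1.** *Fix $n\ge3$. Let $Z\subset\Xi_n$ and $Z'\subset\Xi'_n$ be subgroups, and let $(\xi,\xi')\in Z\times Z'$ be admissible. Then*
$$\mathbb E_x\,1[Z_n(x)=Z,\ Z'_n(x)=Z']\ \mathbf e(\Phi(x))$$
*is negligible.*

*Proof.* The parameter groups have $\exp(O(\Lambda^3))$ chains of subgroups. By Möbius inversion, we may replace the equalities by inclusions $Z_n(x)\supset Z$ and $Z'_n(x)\supset Z'$.

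At a further cost of $\exp(O(\Lambda))$, prescribe $\chi_{x_b}(\sigma_{x_j})$ for all $j\ne b$, and the values at $\sigma_{x_b}$ of the cocycles in hypothesis 2 of Proposition 7.2. Put $J=I\cup\{a,b\}$ and fix the coordinates outside $J$. Let $\mathcal E\subset\prod_{j\in J}\Omega_j$ be the set defined by all these conditions.

If all but one vertex of a $J$-box lie in $\mathcal E$, then so does the last. For the inclusions this is Lemma 5.1(a). Each remaining condition involves at most two of the $n\ge3$ variables.

*First application of Cauchy–Schwarz.* Applying it once in each variable, and then using Proposition 7.2, we get
$$\big|\mathbb E\,1_{\mathcal E}\,\mathbf e(\Phi)\big|^{2^n}\le\mathbb E_{x^0,x^1}\,1[\text{box}\subset\mathcal E]\ \mathbf e(-t_b\lambda\Delta_J\Psi).$$
Fix $x^0$ and let $x=x^1$ vary. The condition $x\in\mathcal E$ is redundant, and every other vertex is independent of some coordinate of $x$. The average over $x$ therefore has the form
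$$\mathbb E_x\,\mathbf e(-t_b\lambda\Psi(x))\prod_{j\in J}f_j(x),\tag{8.2}$$
where $|f_j|\le1$ and $f_j$ is independent of $x_j$. Moreover $f_b$ vanishes unless $(x_I,x_a,x_b^0)\in\mathcal E$, and $f_a$ vanishes unless $(x_I,x_a^0,x_b)\in\mathcal E$.

*Second application of Cauchy–Schwarz.* Applying it in the variables of $I$ removes the $f_i$ with $i\in I$. The $2^{n-2}$-th power of the absolute value of (8.2) is at most the average, over $I$-boxes $\square$, of
$$\mathbb E_{P\in\Omega_a,\,Q\in\Omega_b}\ \alpha(P)\beta(Q)\,\mathbf e\big(-t_b\lambda\Delta_I\Psi(\cdot,P,Q)\big).\tag{8.3}$$
Here $|\alpha|,|\beta|\le1$. The function $\alpha(P)$ vanishes unless $\square\times\{(P,x_b^0)\}\subset\mathcal E$, and $\beta(Q)$ vanishes unless $\square\times\{(x_a^0,Q)\}\subset\mathcal E$.

Degenerate boxes form a negligible proportion. So fix a non-degenerate $\square$ with $\alpha\not\equiv0$. We show that Lemma 4.2 applies to (8.3).

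*The module.* Let $\rho$ be the $\mathcal A$-valued representation on $\square$ with $a$ and $b$ omitted, and let $\bar\rho$ be its reduction. Let $N$ consist of the block upper triangular matrices $Y$ over $\bar{\mathcal A}$ with $Y_{11}=Y_{33}=0$. Let $\mathfrak F$ act on $N$ by conjugation through $\bar\rho$.

This action does not involve the corner entry of $\bar\rho$. By Lemma 5.1(b), $N$ is therefore a $G$-module. It has bounded order, and it is unramified outside $S$ and the $2(n-2)$ primes defining $\square$. Put $w(Y)=\operatorname{top}Y_{13}$.

*Invariance of $w$.* If $\beta(Q)\ne0$, then (5.1) and (5.3) give $C(\sigma_Q)=C'(\sigma_Q)=0$. Also $\kappa(\sigma_Q)\equiv1\pmod\lambda$. So multiplying $Y$ on either side by $\bar\rho(\sigma_Q)$ does not change $Y_{13}$. In particular, $\sigma_Q$ fixes $w$.

*Invariance of $m_a$.* If $\alpha(P)\ne0$, the same formulas give
$$\bar\rho(\sigma_P)=\begin{pmatrix}1&p'_aM-p'_a&*\\0&M&p_a-Mp_a\\0&0&1\end{pmatrix}$$
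for some $M$. Direct multiplication shows that this matrix commutes with $m_a$.

*The phase.* Restoring the coordinate $x_a=P$ replaces $\rho$ by $(1+\lambda\theta_{P,m_a})\rho$ modulo $\lambda^2\mathcal A$, as one checks on generators. On the support of $\beta$, this gives
$$\Delta_I\Psi\equiv(\text{a function of }Q)-\lambda^{n-1}w(\theta_{P,m_a}(\sigma_Q))\pmod{\lambda^n}.$$
After changing $\beta$, the kernel of (8.3) is thus $e\big(t_b\,w(\theta_{P,m_a}(\sigma_Q))\big)$.

*Non-degeneracy.* For $i\in I$, the matrices $m_i$ have a common reduction $m$. Let $g$ be the product of the $\tau_P$ over the $n-2$ primes of $\square$ with superscript $1$. It acts on $N$ by $\prod_{i\in I}(1+z_i\operatorname{ad}m)$. So $w(gm_a)$ is the corner entry of $(\operatorname{ad}m)^{n-2}(m_a-m)$.

On strictly block upper triangular matrices,
$$\operatorname{ad}m:\ (Y_{12},Y_{23},Y_{13})\longmapsto(-Y_{12},\ Y_{23},\ o'Y_{23}+Y_{12}o).$$
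Starting from $m_a-m=(p'_a-o',\,o-p_a,\,0)$, we obtain
$$w(gm_a)=-\langle o',p_a-o\rangle-(-1)^n\langle p'_a-o',o\rangle.$$
This is non-zero by (8.1). By Lemma 4.2, the average (8.3) is negligible. ∎

## 9. Proof of the Main Theorem

By Lemma 3.1, it suffices to work uniformly on good grids. We discard the exceptions to Lemma 3.2.

**Choosing the lattice.** Let $c$ represent a non-zero class of $\operatorname{Sel}(V_{\chi_x})$. In the associated affine action on $V$, each $\tau_{x_j}$ has a unique fixed point $p_j$. This point is fixed by all of $G_{x_j}$, since inertia is normal there.

Let $T$ be the $O$-span of the differences between points in the union of the orbits of the $p_j$. It is bounded and stable. It is non-zero, since otherwise the action has a fixed point and $c$ is a coboundary. As $V$ is irreducible, $T$ is a lattice. After scaling $c$, it belongs to a fixed finite list.

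Move the origin to a large centre. Then $c$ and all the $p_j$ are $T$-valued, and the centres span modulo $\lambda$. The reductions of $c$ lie in every $Z_n(x)$.

We claim that the large centres already span. Otherwise their orbits span $T^\circ/\lambda T$ for a stable lattice $T^\circ\subsetneq T$. Then $c$ takes values in $T^\circ$, and some small centre lies outside $T^\circ$. The restriction of $c\bmod\lambda T^\circ$ to $G_L$ is a homomorphism. It is ramified above that small prime, and locally trivial above every large $x_j$. Composing with a suitable functional contradicts Lemma 3.2.

By Proposition 6.1(a), $c\bmod\lambda^2$ is full, except on a set of $x$ of probability $o(1)$. The same argument applies to $V'$.

It remains to fix $T$ and $T'$ and to bound the probability that $x$ is *bad*. This means that there are Selmer cocycles $c,c'$, with values and centres in $T,T'$, whose reductions are both full.

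**Bounding the first layer.** Suppose $W'(x)$ contains a full element. Every element that agrees with it at $3|\bar T'|$ suitably chosen centres is also full. So the full elements form a proportion $\gg1$ of $W'(x)$. By Proposition 6.1(b) and Markov's inequality, for any $B>1$,
$$\Pr(x\text{ bad},\ |W'(x)|>B)\ll1/B.\tag{9.1}$$

**Finding admissible pairs.** Fix an integer $k\ge1$, and let $x$ be bad. For $X$ large, there are $2k$ indices in $B_1$ at which $(p_i,p'_i)\bmod\lambda$ takes a common value $(o,o')$.

The pairing $\bar T'\times\bar T\to\mathbb F_\ell$ is non-zero. By fullness, there is $b\in B_3$ with $\langle o'-p'_b,\cdot\rangle\ne0$ on $\bar T$. Move the two origins to $p_b$ and $p'_b$. By fullness again, there is $a\in B_2$ with $\langle o',p_a-o\rangle\ne0$.

Since $\ell$ is odd, (8.1) now holds for at least one parity of $n$. Thus $Z_n(x)\times Z'_n(x)$ contains an admissible pair for at least $k$ values of $n$ in $[3,2k+2]$.

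**Descent.** Call $x$ *active at $n$* if $|W'_n(x)|\le B$ and $Z_n(x)\times Z'_n(x)$ contains an admissible pair. This depends only on the two subgroups of the parameter groups.

For each active pair of subgroups, choose an admissible pair and apply Proposition 8.1. Up to a negligible probability, $\Phi(x)\ne0$ for at least half of the corresponding $x$. By Lemma 7.1, $\Phi(x)\ne0$ forces $W'_{n+1}(x)\ne W'_n(x)$. Summing over the pairs of subgroups gives
$$\Pr(\text{active at }n)\le2\Pr(\text{active at }n,\ W'_{n+1}\ne W'_n)+o(1).$$

A decreasing chain of $\ell$-groups of order at most $B$ drops at most $\log_\ell B$ times. Summing over $3\le n\le2k+2$ therefore gives
$$k\Pr(x\text{ bad},\ |W'(x)|\le B)\le2\log_\ell B+o(1).$$
Together with (9.1), this yields
$$\limsup_{X\to\infty}\ \sup_\Omega\ \Pr(x\text{ bad})\ll\frac1B+\frac{\log B}{k}.$$
Let $k\to\infty$ and then $B\to\infty$. ∎

## 10. The applications

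**Proof of Theorem 2.** Let $\mathcal C$ be the smooth projective curve of $K$, and let $j$ be the inclusion of its generic point. For almost all $\chi$, some inertia group acts on $V_\chi$ by non-trivial scalars. Then $H^0$ and $H^2$ of $j_*V_\chi$ on $\bar{\mathcal C}$ vanish, and Grothendieck's formula reads
$$L(V_\chi,u)=\det\big(1-u\,\mathrm{Frob}\mid H^1(\bar{\mathcal C},j_*V_\chi)\big).$$

The eigenvalues are $\ell$-adic units, so we may assume that $u_0$ is a unit. After a constant twist we may assume $u_0=1$. Vanishing then means that Frobenius has a non-zero fixed vector. To rule this out, we may restrict scalars to $\mathbb Q_\ell(\zeta)$ and assume that $V$ is irreducible.

The fixed space is $H^1(\mathcal C,j_*V_\chi)$, which is $\operatorname{Sel}(V_\chi)$ for the unramified local conditions. The annihilators of these conditions are the unramified conditions for $V'_\chi$. By Poincaré duality, Frobenius has eigenvalue $1$ for $V_\chi$ if and only if it does for $V'_\chi$. So vanishing makes both Selmer groups non-zero, and the Main Theorem applies. ∎

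**Proof of Theorem 1.** By the theorems of Faltings, Zarhin and Mori, $V_\ell(A)\otimes\mathbb Q_\ell(\zeta)$ is semisimple. Over a number field, each irreducible summand $V$ is cut out by an idempotent $\varepsilon\in\operatorname{End}(A)\otimes\mathbb Q_\ell(\zeta)$. The Kummer local conditions are zero for $v\nmid\ell$ and are compatible with endomorphisms. They therefore decompose along the summands.

The global invariants of $V_\chi$ and $V'_\chi$ vanish, as do the local invariants at finite places. The Greenberg–Wiles formula gives
$$\dim\operatorname{Sel}(V_\chi)-\dim\operatorname{Sel}(V'_\chi)=\sum_{v\mid\ell}\dim\mathcal L_v-\sum_{v\mid\infty}\dim V^{G_v}.$$
For function fields, both sums are empty.

For number fields, the logarithm and the normal basis theorem show that the first sum is the rank of $\varepsilon$ on $\operatorname{Lie}A\otimes_{\mathbb Q}\mathbb Q_\ell(\zeta)$. The second is its rank on $\bigoplus_{v\mid\infty}H_1(A(\bar K_v),\mathbb Q)^{G_v}\otimes\mathbb Q_\ell(\zeta)$. The two underlying rational $\operatorname{End}(A)$-modules become isomorphic over $\mathbb R$, so they are isomorphic.

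The two Selmer groups thus have equal dimension. By the Main Theorem, both vanish for almost all $\chi$. Applying this to all summands and all non-trivial powers of $\chi$ gives the equality of Selmer coranks. It also shows that $A(K_\chi)/A(K)$ is finite.

Suppose this quotient is non-zero. Take a point $R$ whose class has prime order $d$, and a generator $g$ of $\operatorname{Gal}(K_\chi/K)$. Then $gR-R$ is a non-zero $d$-torsion point. It reduces to zero at every prime of good reduction that ramifies in $K_\chi$.

Such primes must have residue characteristic $d$. In a number field, there are at most $[K:\mathbb Q]$ of them. In a function field, we must have $d=\operatorname{char}K$, and only finitely many primes kill a non-zero point of the finite group $A(K^{\rm sep})[d]$. In both cases $\chi$ has boundedly many ramified primes. By Lemma 3.1, such $\chi$ have density zero. ∎

**Proof of Corollary 3.** Under the stated hypotheses, the main conjecture holds for $E$ over every abelian $\ell$-extension of $\mathbb Q$, by Pollack–Weston [PW, Theorem 4.2]. Comparing it over $K_\chi$ and over $\mathbb Q$ identifies $\prod_{i=1}^{\ell-1}L_\ell(E,\chi^i)$, up to a unit after inverting $\ell$, with the characteristic series of the part of the dual Selmer group belonging to the non-trivial characters.

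By Theorem 1 and Mazur's control theorem, this series is non-zero at the trivial character for almost all $\chi$. The interpolation formula then gives $L(E,\chi,1)\ne0$. ∎
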